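\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\def\di{{\rm d}}
\def\R{\mathbb{R}}
\def\CP{\mathbb{CP}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\let\p\partial
\let\w\wedge
\let\f\varphi
\let\al\alpha
\let\la\lambda

\begin{document}

\title{Conformally related Kähler metrics on compact four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ambikähler structure is a pair of conformally related Kähler metrics inducing opposite orientations on a four-manifold. We classify these structures on compact manifolds. Apart from local products and the Calabi and ambitoric examples, they form three explicit finite-dimensional families.
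\end{abstract}
\maketitle

\section{Introduction}

A Riemannian metric has special holonomy if its restricted holonomy group is a proper subgroup of $\mathrm{SO}(n)$. This property is usually lost under a non-constant conformal change, and one may ask for the compact conformal manifolds on which it occurs twice. The question belongs to the program described in \cite{mp}, whose aim is to list the compact Riemannian manifolds with special holonomy admitting a second Weyl connection with special holonomy. It is the case where this connection is exact. The closed non-exact case is treated in \cite{bfm}, and reducible Weyl connections on Kähler manifolds in \cite{mp}.

Madani, Moroianu and Pilca \cite{mmp} and Moroianu \cite{mor} reduced the exact case, up to finite coverings, to three situations: triple warped products, the Calabi Ansatz in dimension at least $6$, and {\em ambikähler} structures in dimension $4$. The first two are explicit constructions. The third is only a name for a pair of conformal Kähler metrics with opposite orientations, and these papers leave its classification open.

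Ambikähler structures were introduced by Apostolov, Calderbank and Gauduchon \cite{acg1,acg2}. Their examples are products, metrics of Calabi type and ambitoric metrics, and they classified the toric case. The same examples are characterized by curvature conditions in \cite{acg1,jel}, by Killing $2$-forms in \cite{gm}, and by the integrability of a distribution in \cite{jel2}.

In this paper we classify compact ambikähler manifolds with no assumption on symmetry, curvature or analyticity (Theorem \ref{main}). There are exactly three further families, which we construct in Section \ref{sex}:
\begin{itemize}
\item a two-parameter family which is locally of cohomogeneity one, on $\CP^1\times\CP^1$ and on a ruled surface over each curve of positive genus;
\item a three-parameter family on the Grassmannian of oriented planes in $\R^4$, whose generic member has finite automorphism group;
\item a three-parameter family on Hirzebruch surfaces, invariant under a circle action.
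\end{itemize}
This settles the remaining case of \cite{mmp,mor}. It also determines the underlying complex surfaces (Corollary \ref{cor}). Non-closed Weyl connections with irreducible holonomy in dimension $4$ are not considered here.

Here is an outline of the proof. We show that each of the two complex structures carries two canonical holomorphic sections of its anticanonical bundle. If they vanish, the structure is of Calabi type. If they are proportional for both complex structures, it is ambitoric or of cohomogeneity one. Otherwise we prolong the structure equations, in the manner of Cartan and Bryant \cite{bry}, and find two possibilities. Either reversing the sign of the metric on a plane field makes it conformally flat, which leads to the Grassmannian, or there is a circle action, obtained by averaging over the fibres of a map to $\R^3$. In the latter case the metric is governed by two polynomials in the moment maps, which we determine by localization at the fixed points.

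\section{Preliminaries}

\subsection{Ambikähler structures}

\begin{defn}
An {\em ambikähler structure} on a connected four-manifold $M$ is a pair of Kähler structures $(g_+,J,\omega_+)$ and $(g_-=e^{2\psi}g_+,I,\omega_-)$ inducing opposite orientations. Two such structures are {\em equivalent} if they become isomorphic after multiplying $g_\pm$ by constants, changing the signs of $J$ or $I$, and possibly exchanging the two Kähler structures.
\end{defn}

The endomorphisms $I$ and $J$ commute, so $\mathrm TM=T_1\oplus T_2$ with $I=J$ on $T_1$ and $I=-J$ on $T_2$. If $\psi$ is constant this splitting is parallel. {\em We always assume that $\psi$ is non-constant}, and we write $\la:=e^{2\psi}$.

Let $X,Y$ be local $(1,0)$-vectors for $J$ spanning $T_1,T_2$, with dual forms $\f_1,\f_2$ such that $\omega_+=i(\f_1\w\bar\f_1+\f_2\w\bar\f_2)$. The $(1,0)$-forms of $I$ are $\f_1,\bar\f_2$. Since $g_+$ is Kähler and $I$ is integrable, there are real $1$-forms $\rho_1,\rho_2$ and functions $B,C$ with
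\begin{equation}\label{str}
\begin{split}
\di\f_1&=-i\rho_1\w\f_1+B\f_2\w\bar\f_2+\bar C\f_1\w\f_2,\\
\di\f_2&=-i\rho_2\w\f_2+C\f_1\w\bar\f_1+\bar B\f_2\w\f_1,
\end{split}
\end{equation}
and $\di\omega_-=0$ reads $\di\psi=\bar B\f_1+\bar C\f_2+B\bar\f_1+C\bar\f_2$. The $\rho_j$ define connections $D$ on $T_1,T_2$, so that $DB=\di B+i\rho_1B$. On $B,C$ and their derivatives, the subscripts $1,\bar1,2,\bar2$ denote covariant derivatives along $X,\bar X,Y,\bar Y$. From $\di^2\psi=0$ and $\di^2\f_1=0$ we get
\begin{equation}\label{B}
B_{\bar1}=B^2,\qquad B_1\in\R,\qquad B_{\bar2}=C_{\bar1}=:H,\qquad B_2=\overline{C_1}=:G,
\end{equation}
\begin{equation}\label{curv}
\begin{split}
i\di\rho_1={}&K_1\f_1\w\bar\f_1+(B_1+C_2-|B|^2)\f_2\w\bar\f_2\\
&+2i\,\mathrm{Im}\big((\bar G-\bar BC)\f_1\w\bar\f_2+BC\bar\f_1\w\bar\f_2\big),
\end{split}
\end{equation}
with $K_1$ real. Then $D^2B=iB\,\di\rho_1$ gives
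\begin{equation}\label{H}
\begin{gathered}
H_{\bar1}=3BH,\qquad G_{\bar1}=B(G+B\bar C),\qquad H_1=B_{1\bar2}+B(\bar G-\bar BC),\\
G_1=B_{12}-\bar CB_1+\bar B(G-B\bar C),\qquad K_1B=2BB_1-B_{1\bar1}+CG-\bar CH.
\end{gathered}
\end{equation}
These formulas remain true after exchanging $1\leftrightarrow2$, $B\leftrightarrow C$, $G\leftrightarrow\bar G$.

\begin{lemma}\label{hol}
The bivectors $\sigma_1:=e^{-3\psi}H\,X\w Y$ and $\sigma_2:=e^{-\psi}(H-2BC)X\w Y$ are $J$-holomorphic. The bivectors $\tau_1:=e^{-3\psi}(G+B\bar C)X\w\bar Y$ and $\tau_2:=e^{-\psi}(G-B\bar C)X\w\bar Y$ are $I$-holomorphic.
\end{lemma}
\begin{proof}
By \eqref{str}, $\di(\f_1\w\f_2)=-i(\rho_1+\rho_2)\w\f_1\w\f_2$ and
$$\di(\f_1\w\bar\f_2)=-(i\rho_1-i\rho_2+B\bar\f_1+\bar C\f_2)\w\f_1\w\bar\f_2.$$
By \eqref{B} and \eqref{H}, the derivatives of $H$, $H-2BC$, $G+B\bar C$, $G-B\bar C$ along $\bar X$ are obtained by multiplying them by $3B$, $B$, $2B$, $0$ respectively. This proves the holomorphicity along $T_1$. The case of $T_2$ is symmetric.
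\end{proof}

Note that
\begin{equation}\label{BC}
2BC\,X\w Y=e^\psi(\la\sigma_1-\sigma_2),\qquad 2B\bar C\,X\w\bar Y=e^\psi(\la\tau_1-\tau_2).
\end{equation}
If $BC=0$ on an open set, then $H=0$ there by \eqref{B}, so $\sigma_1=\sigma_2=0$ everywhere. Hence either $BC\equiv0$, or $M^\circ:=\{BC\ne0\}$ is dense.

\subsection{The canonical frame}
On $M^\circ$ the forms $\al_1:=\bar B\f_1$, $\al_2:=\bar C\f_2$, $\al_3:=\bar\al_1$, $\al_4:=\bar\al_2$ are independent of all choices. Their dual frame $(X_j)$ satisfies $X_j\psi=1$. We put $V_1:=X_1-X_3$, $V_2:=X_2-X_4$ and
$$m:=e^{-\psi}|B|^2,\quad m':=e^{-\psi}|C|^2,\quad\ell:=e^{-\psi}B_1,\quad\ell':=e^{-\psi}C_2,\quad\bar a:=\frac H{BC}-1,\quad b:=\frac G{B\bar C}.$$
The first four functions are smooth on $M$. Equations \eqref{str} and \eqref{B} become
\begin{equation}\label{br}
\begin{gathered}
{}[X_1,X_2]=a(X_1-X_2),\qquad[X_2,X_3]=b(X_2-X_3),\\
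m[X_1,X_3]=\ell V_1-m'V_2,\qquad m'[X_2,X_4]=\ell'V_2-mV_1,\\
X_1m=\ell,\quad X_2m=(a+b)m,\quad X_2m'=\ell',\quad X_1m'=(a+\bar b)m',
\end{gathered}
\end{equation}
and
\begin{equation}\label{om}
\omega_\pm=ie^{\mp\psi}\Big(\frac{\al_1\w\al_3}m\pm\frac{\al_2\w\al_4}{m'}\Big).
\end{equation}
Conversely, \eqref{br} and $X_j\psi=1$ imply that $J,I$ are integrable and that the forms \eqref{om} are closed.

Let $\bar u:=\sigma_2/\sigma_1$ and $v:=\tau_2/\tau_1$; these may be identically $\infty$. Then $X_1,X_2$ annihilate $u$, while $X_2,X_3$ annihilate $v$, and
\begin{equation}\label{ab}
a=\frac{\la+u}{\la-u},\quad b=\frac{\la+v}{\la-v},\qquad X_1a=X_2a=1-a^2,\quad X_2b=X_3b=1-b^2.
\end{equation}

Besides complex conjugation, the system has two symmetries. The first exchanges $1\leftrightarrow2$, $3\leftrightarrow4$, $b\leftrightarrow\bar b$, and primed with unprimed letters. The second, which we call the {\em formal symmetry}, exchanges $2\leftrightarrow4$, $a\leftrightarrow\bar b$, $\bar a\leftrightarrow b$ and changes the signs of $m',\ell'$. We write $\ell_j:=X_j\ell$, $\ell'_j:=X_j\ell'$ and
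$$\Sigma:=a+b-\bar a-\bar b,\qquad\Sigma':=a+\bar b-\bar a-b,\qquad\Delta:=a+\bar a-b-\bar b.$$
Thus $V_2m=\Sigma m$ and $V_1m=0$. Since $(\al_1+\al_3)([V_1,V_2])=\Delta$, the fields $V_1,V_2,[V_1,V_2]$ span $\ker\di\psi$ wherever $\Delta\neq0$.

Applying the brackets \eqref{br} to $m$ gives
\begin{equation}\label{jac}
mX_3a=\ell_2-m-a(bm+\ell),\qquad mX_1b=\ell_2-m-b(am+\ell),\qquad V_1\ell=-m'\Sigma.
\end{equation}
In particular $k:=\ell_1-m+(a-\bar b)m'$ is real, and \eqref{H} gives $K_1=e^\psi(\ell-k-m-m')$. Applying $[X_2,X_3]$ and $[X_1,X_3]$ to $a$, and then $[X_1,X_2]$ to $\ell$, gives in turn
\begin{equation}\label{pro}
\begin{gathered}
X_2\ell_2=\ell+3(a+b)m,\\
X_1\ell_2=a(k+m-\ell_2-\ell')+(a+b)m+3\ell+\ell'_1-2m',\qquad X_2k=3\ell.
\end{gathered}
\end{equation}
The formal symmetry fixes $k$ and changes the sign of $k'$. By \eqref{br} and \eqref{pro}, the real $1$-forms
$$\eta:=\ell'\di\psi-\di m',\qquad\chi:=\tfrac13\di k-\ell\,\di\psi$$
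vanish on $T_2$. Similarly $\eta'$ and $\chi'$ vanish on $T_1$.

\begin{lemma}\label{par}
One has $\chi\w\eta=0$ and $\chi'\w\eta'=0$.
\end{lemma}
\begin{proof}
Write $\chi_j:=\chi(X_j)$ and $q:=-m'/m$. Evaluating $\di\chi=\di\psi\w\di\ell$ on the frame yields
\begin{equation}\label{chi}
\chi_1-\chi_3=qV_2\ell,\qquad X_2\chi_1=\ell_1-\ell_2-a\chi_1,\qquad X_2\chi_3=\ell_3-\ell_2-b\chi_3.
\end{equation}
The last two equations and their conjugates give
$$(X_2+X_4)(\chi_1-\chi_3)=2V_1\ell-(a+\bar b)\chi_1+(\bar a+b)\chi_3.$$
Put $e':=\ell'/m'$. By \eqref{pro}, $(X_2+X_4)V_2\ell=3m\Sigma-[X_2,X_4]\ell=2m\Sigma-e'V_2\ell$. So the first equation in \eqref{chi} gives
$$(X_2+X_4)(\chi_1-\chi_3)=2V_1\ell+(e'-a-b-\bar a-\bar b)(\chi_1-\chi_3).$$
Hence $(e'-\bar a-b)\chi_1=(e'-a-\bar b)\chi_3$. This is the claim, as $\eta(X_1)=m'(e'-a-\bar b)$.
\end{proof}

\subsection{Infinitesimal automorphisms}
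On $\R^3$ with coordinates $x,y,\psi$ we consider
$$\p_1:=e^{-\psi}\p_x+e^\psi\p_y,\qquad\p_2:=e^{-\psi}\p_x-e^\psi\p_y.$$
These fields commute, and $[\p_\psi,\p_1]=-\p_2$, $[\p_\psi,\p_2]=-\p_1$.

Let $Z$ be an infinitesimal automorphism with $Z\lrcorner\omega_+=\di x$ and $Z\lrcorner\omega_-=\di y$. Consider a point of $M^\circ$ where $\di x\w\di y\w\di\psi\ne0$. Near it, invariant functions are functions of $x,y,\psi$, on which the frame acts by
\begin{equation}\label{th}
X_1=\p_\psi+\theta_1\p_1,\qquad X_2=\p_\psi+\theta_2\p_2.
\end{equation}
With $\theta_3:=\bar\theta_1$ and $\theta_4:=\bar\theta_2$ we have $Z=im(\theta_1X_3-\theta_3X_1)+im'(\theta_2X_4-\theta_4X_2)$. Since $Z\psi=0$, there are real functions $R,R',\Omega$ with
\begin{equation}\label{R}
m\theta_1=R+i\Omega,\qquad m'\theta_2=R'-i\Omega.
\end{equation}
Put $N:=m|\theta_1|^2$, $N':=m'|\theta_2|^2$ and $Z_j:=\f_j(Z)$. Then $|Z_1|^2=e^{-\psi}N$ and $R+i\Omega=-iB\bar Z_1$. In particular $N,N',R,R',\Omega$ are smooth wherever $Z$ is defined.

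\begin{lemma}\label{biq}
The functions $N,N'$ are polynomials in $x,y$ of degree at most two in each variable. For some constants $m_0,m_0'$,
\begin{equation}\label{mN}
\begin{aligned}
R&=-\tfrac12\p_2N,&\quad m&=\tfrac12(\la N_{yy}+\la^{-1}N_{xx}-N_{xy})+m_0,\\
R'&=-\tfrac12\p_1N',& m'&=\tfrac12(\la N'_{yy}+\la^{-1}N'_{xx}+N'_{xy})+m'_0.
\end{aligned}
\end{equation}
Moreover $\Omega^2=mN-R^2=m'N'-R'^2$, and
\begin{equation}\label{DZ}
DZ_1=-i(\p_1N-R+i\Omega)\f_1-\bar CZ_1\f_2-B(Z_2\bar\f_2-\bar Z_2\f_2).
\end{equation}
\end{lemma}
\begin{proof}
The relations $[Z,X_j]=0$ give
\begin{equation}\label{kil}
X_1\theta_1=0,\qquad X_2\theta_1=-a\theta_1-\theta_2,\qquad X_2\theta_3=-b\theta_3-\theta_2.
\end{equation}
Thus $X_2N=-2R\theta_2$. As $\theta_2$ is not real, $\p_\psi N=0$ and $\p_2N=-2R$. Likewise $\p_1m=0$ and $\p_\psi m=\ell$. By \eqref{th} and \eqref{kil},
\begin{equation}\label{13}
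[X_1,X_3]=(\theta_1-\theta_3)\big(\p_1(\theta_1+\theta_3)\,\p_1+\p_2\big).
\end{equation}
Comparing with \eqref{br} we get $\p_\psi m=2\p_1R=\la N_{yy}-\la^{-1}N_{xx}$. Hence $m=\frac12(\la N_{yy}+\la^{-1}N_{xx})+m_1(x,y)$. The coefficients of the powers of $e^\psi$ in $\p_1m=0$ give $N_{xxx}=N_{yyy}=0$ and $\di m_1=-\frac12\di N_{xy}$. The primed statements are symmetric.

Finally, $\mathcal L_Z\f_1$ is a multiple of $\f_1$. By \eqref{str} this gives \eqref{DZ} up to the coefficient of $\f_1$, which is found by differentiating $|Z_1|^2=e^{-\psi}N$.
\end{proof}

\subsection{Existence and extension principles}
We use {\em Cartan's theorem} in the following form \cite[Appendix]{bry}. Let $E_1,\dots,E_n$ be vector fields on a manifold $\mathcal O$ with $[E_j,E_k]=\sum c_{jk}^lE_l$, and suppose that the Jacobi identity holds for these relations when the $E_l$ are treated as independent. Then over each point of $\mathcal O$ there is a germ of $n$-manifold mapping to $\mathcal O$, with a frame which is related to $(E_j)$ and has the same brackets. The germ is unique up to isomorphism, and it is analytic if the data are. The orbits of a family of analytic vector fields are analytic submanifolds \cite{nag}, and may serve as $\mathcal O$.

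A set is {\em negligible} if its three-dimensional Hausdorff measure is zero. By Fubini's theorem, every path is a limit of piecewise smooth paths avoiding a given closed negligible set.

\begin{lemma}\label{ext}
Let $S$ be a closed negligible subset of a simply connected four-manifold $M$. Let $e$ be a point over $M\setminus S$ of a bundle with complete connection on $M$. If every point obtained from $e$ by parallel transport in $M\setminus S$ lies on a local parallel section, then $e$ lies on a global one.
\end{lemma}
\begin{proof}
The curvature vanishes at these points. By approximation it vanishes at all points obtained from $e$ by parallel transport in $M$. The parallel transport of $e$ is thus invariant under homotopy.
\end{proof}

We apply this to Kostant's connection \cite{kos}, whose parallel sections are the Killing fields. We also apply it to the rolling connection, whose parallel sections are the local isometries into a given complete manifold.

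\section{Compact examples}\label{sex}

\begin{example}[\cite{acg1,acg2}]\label{cal}
Let $L$ be a holomorphic line bundle of non-zero degree over a compact Riemann surface $(S,g_S,\omega_S)$, with a suitably normalized connection form $\theta$ satisfying $\di\theta=\omega_S$. The structures of {\em Calabi type} on $\mathbb P(\mathcal O\oplus L)$ are
$$g_+=zg_S+F(z)^{-1}\di z^2+F(z)\theta^2,\qquad g_-=z^{-2}g_+.$$
Here $z$ ranges over a compact interval in $(0,\infty)$, and $F$ vanishes only at its ends, with the slopes required for smoothness. An {\em ambitoric} structure is one invariant under an effective action of a $2$-torus which is Hamiltonian for both $\omega_\pm$. Their explicit form and their compactifications are given in \cite{acg1,acg2}.
\end{example}

\begin{example}\label{gr}
Let $\mathrm{Gr}\simeq S^2\times S^2$ be the Grassmannian of oriented planes $\Pi\subset\R^4$. Its tangent space at $\Pi$ is $\Pi^*\otimes(\R^4/\Pi)$. A scalar product $Q$ on $\R^4$ induces on the two factors scalar products $q,n$, area forms $\epsilon_q,\epsilon_n$ and complex structures $j_q,j_n$. For the symmetric metric $q\otimes n$, the complex structures $j_q\otimes1$, $1\otimes j_n$ and their Kähler forms $\epsilon_q\otimes n$, $q\otimes\epsilon_n$ are parallel.

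Given two non-proportional scalar products $Q,Q'$, set
$$J:=j_q\otimes1,\quad\omega_+:=\epsilon_{q'}\otimes n',\qquad I:=1\otimes j_{n'},\quad\omega_-:=q\otimes\epsilon_n.$$
The complex structures are integrable and the forms are closed. Both associated metrics are positive multiples of $q\otimes n'$, so we obtain an ambikähler structure. Here $\la$ is proportional to $|\Pi|^2_{Q'}/|\Pi|_Q^2$, where $|\Pi|$ denotes the area of a basis.

An automorphism preserves the conformal class of $g_+(IJ\cdot,\cdot)$, which is the flat class of signature $(2,2)$ with symmetry algebra $\mathfrak{sl}(4,\R)$. So the infinitesimal automorphisms form the algebra $\mathfrak{so}(Q)\cap\mathfrak{so}(Q')$. It is zero if the eigenvalues of $Q'$ with respect to $Q$ are distinct.
\end{example}

\begin{example}\label{coh}
Fix $\tau\ne0$ and $\varkappa\ge1$. Let $\pm$ be the sign of $\tau$ and let $\varepsilon:=\coth\tau-\frac12(\varkappa+\varkappa^{-1})$. Let $S$ be the simply connected complete surface of curvature $\pm4\varepsilon$, and $\mathrm G$ its group of direct isometries. It has left-invariant forms $\theta,\rho$ with $\di\theta=-i\rho\w\theta$ and $\di\rho=\mp2i\varepsilon\,\theta\w\bar\theta$.

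On $P:=\mathrm G\times_{S^1}\CP^1$ take the fibre coordinate $w$ for which $w\theta$ is well defined, and put $\varpi:=\di w-i\rho w+\bar\theta\pm\varepsilon w^2\theta$. The equation $\varpi=0$ is a flat connection. With $\theta,\varpi$ as $(1,0)$-forms, $P$ is biholomorphic to $S\times\CP^1$. The invariants $t:=\pm|w|^2$, $\zeta_1:=\pm w\theta$, $\zeta_2:=\pm\bar w\varpi$ satisfy
$$\di t=2\,\mathrm{Re}\big(\zeta_2-(1+\varepsilon t)\zeta_1\big),\qquad t\,\di\zeta_1=(\zeta_2-\bar\zeta_1)\w\zeta_1,$$
$$t\,\di\zeta_2=\big(\bar\zeta_2-(1+2\varepsilon t)\zeta_1-\varepsilon t\bar\zeta_1\big)\w\zeta_2.$$
Define $\psi$ by $\coth\psi=\coth\tau+1/t$. Put $a:=\coth\psi$, $b:=\coth(\psi-\tau)$, $h:=\tanh(\psi/2)$, and define $\al_1,\al_2$ by
$$\Theta_1:=\al_1+\frac h\varkappa\al_2=-\frac{2h(\varkappa-h)}{\varkappa(1-h^2)t}\zeta_1,\qquad\Theta_2:=h\al_1+\frac1\varkappa\al_2=\frac{4h^2}{(1-h^2)(\varkappa-h)t^2}\zeta_2.$$
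We have $2ah=1+h^2$, $(a^2-1)t=a-b$ and $2\varkappa h(1+\varepsilon t)=t(1-\varkappa h)(\varkappa-h)$. With these identities, differentiation gives $\di\psi=\sum\al_j$ and
\begin{align*}
\di\Theta_1&=\big((a-\varkappa^{-1})\al_2+(a+b-h)\al_3+b\al_4\big)\w\Theta_1,\\
\di\Theta_2&=\big((a-\varkappa)\al_1+b\al_3+(a+b-h)\al_4\big)\w\Theta_2.
\end{align*}
This is the system \eqref{br} for
\begin{equation}\label{mc}
m=|\sinh\psi\,\sinh(\psi-\tau)|,\quad m'=\varkappa m,\quad\ell=(a+b)m,\quad\ell'=\varkappa\ell.
\end{equation}
Near $w=0$, the forms $\al_1/w,\al_2/\bar w$ are a smooth complex coframe and $m/|w|^2$ is smooth and positive. Near $w=\infty$ the same holds for $\bar w\al_1,\bar w\al_2$ and $|w|^2m$. So \eqref{om} extends to a $\mathrm G$-invariant ambikähler structure $P(\tau,\varkappa)$. It descends to the ruled surface $\Gamma\backslash P$ for every discrete group $\Gamma\subset\mathrm G$ acting freely and cocompactly on $S$. All three signs of the curvature of $S$ occur.
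\end{example}

\begin{example}\label{ex3}
Let $\mu>2$, $\nu\in\R$, $p>0$, and define $\delta$ by $p^2(\nu^2-4\delta)=\mu^2-4$. Put
\begin{equation}\label{NN}
\begin{gathered}
N:=1+\nu xy+\delta x^2y^2-(x^2+y^2+\mu xy),\\
N':=p(1-\nu xy+\delta x^2y^2)-p^{-1}(x^2+y^2-\mu xy),\\
A(x):=(1-x^2)(1-\delta x^2)+\tfrac14(\mu-\nu)^2x^2.
\end{gathered}
\end{equation}
Call $(\mu,\nu,p)$ {\em admissible} if the component $\mathcal D$ of $\{N>0,\,N'>0\}$ containing the origin is bounded and $A(x)>0$ on $\overline{\mathcal D}$. This holds when $\delta=0$ and $\nu<0$, and it is an open condition by Step 1 below. With $\xi_1:=e^\psi x+e^{-\psi}y$, $\xi_2:=e^\psi x-e^{-\psi}y$ and $c:=\mu-\la-\la^{-1}$, set
\begin{equation}\label{mm}
m:=c+\delta\xi_2^2,\qquad m':=p^{-1}c+p\delta\xi_1^2.
\end{equation}
These functions have the form \eqref{mN}, which also defines $R,R'$.
\end{example}

\begin{prop}\label{exist}
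For each admissible triple there is a compact simply connected ambikähler manifold $M(\mu,\nu,p)$ with a circle action whose invariants are \eqref{NN} and \eqref{mm}.
\end{prop}
\begin{proof}
Put $\ell:=\p_\psi m$ and $\ell':=\p_\psi m'$. With $\dot c:=\p_\psi c$, $U:=\nu+2\delta xy$ and $U':=p(\nu-2\delta xy)$, we have
$$R=\tfrac14\dot c\,\xi_1+\tfrac12(U-c)\xi_2,\qquad R'=\tfrac1{4p}\dot c\,\xi_2+\tfrac12(U'-p^{-1}c)\xi_1.$$
It follows that $\p_1m=0$, $\ell=2\p_1R$ and $U=m+\p_2R$, together with the primed analogues. Expanding, we also find
\begin{gather}
R\,\p_2m-2mU=R'\p_1m'-2m'U',\qquad m'\ell-m\ell'=R\,\p_1m'-R'\p_2m,\label{id}\\
\cP:=mN-R^2=m'N'-R'^2=A_0-\la A(x)-\la^{-1}A(y),\label{P}\\
A_0^2-4A(x)A(y)=p^{-1}(\mu^2-4)NN',\label{disc}
\end{gather}
where $A_0$ is a polynomial in $x,y$ with $A_0(0,0)=\mu$.

{\em Step 1: the orbit space.} By \eqref{disc}, $A_0>0$ on $\overline{\mathcal D}$. Where $N=0$, \eqref{P} gives $N_y^2=4A(x)$, $N_x^2=4A(y)$ and $N_xN_y=2A_0$. Where $N'=0$ the same holds for $N'$, except that $N'_xN'_y=-2A_0$. So $\p\mathcal D$ consists of strictly decreasing and strictly increasing arcs, meeting transversally at convex corners. Counting the turning of the boundary shows that $\mathcal D$ is a quadrilateral. Its corners are permuted transitively by the maps $(x,y)\mapsto-(x,y)$ and $(x,y)\mapsto(y,x)$.

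Let $\cN:=\{(x,y,\psi,\Omega):(x,y)\in\overline{\mathcal D},\ \Omega^2=\cP\}$. Its fibres are circles over $\mathcal D$ and points over $\p\mathcal D$, so $\cN$ is homeomorphic to $S^3$. Let $\cN^*$ be the complement of the four {\em nodes} lying over the corners. Over $\{N=0\}$ we have $R=0$ and $\p_1\cP=m\,\p_1N$, and differentiating \eqref{disc} gives $2pA_0m=(\mu^2-4)N'$. Hence $\cN^*$ is smooth, $m,m'\ge0$ on it, and neither $m+N$ nor $m'+N'$ vanishes on it. At the nodes,
\begin{equation}\label{wt}
(\p_1N)^2=(\p_2N')^2=16\sqrt{A(x)A(y)}=:w^2,
\end{equation}
and by symmetry $w>0$ is the same at all four.

{\em Step 2: the structure where $mm'>0$.} Define $\theta_1,\theta_2$ by \eqref{R} and vector fields $X_j$ on $\cN^*$ by \eqref{th}. They are smooth, since $2X_1\Omega=i(\p_1N-\ell\theta_1)$. The polynomial $m\theta^2-2R\theta+N$ has roots $\theta_1,\theta_3$ and is annihilated by $\p_\psi+\theta\p_1$ for constant $\theta$. So $X_1\theta_1=0$, and \eqref{13} gives the second line of \eqref{br}.

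Define $a,b$ by \eqref{kil}. Applying $X_2$ to $N=m\theta_1\theta_3$ and to $2R=m(\theta_1+\theta_3)$ gives
$$m(a+b)=\ell+\theta_2\p_2m,\qquad i\Omega\,m(a-b)=-\p_1\cP+\theta_2(R\,\p_2m-2mU).$$
Since $\p_1\cP=N'\p_1m'-2R'U'$, the first identity in \eqref{id} turns the last equation into $m(a-b)=2U'-\theta_2\p_1m'$. In the same way, the functions $\tilde a,\tilde b$ defined by the primed version of \eqref{kil} satisfy
\begin{equation}\label{at}
m'(\tilde a+\bar{\tilde b})=\ell'+\theta_1\p_1m',\qquad m'(\tilde a-\bar{\tilde b})=2U-\theta_1\p_2m.
\end{equation}
The sum and the difference of the identities \eqref{id} show that $\tilde a=a$ and $\tilde b=b$. This proves the rest of \eqref{br}.

The formal Jacobiator of $X_1,X_2,X_3$ is a linear relation between these four vector fields. It is therefore a multiple of
$$Z:=im(\theta_1X_3-\theta_3X_1)+im'(\theta_2X_4-\theta_4X_2).$$
Its $X_4$-coefficient vanishes by the last line of \eqref{br}, so it is zero. The other triples follow by symmetry. Cartan's theorem now gives local ambikähler manifolds with the required invariants, and $Z$ is an infinitesimal automorphism by \eqref{kil}.

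{\em Step 3: the structure over $\cN^*$.} Where $N>0$ we replace $X_1$ by $m\theta_3X_1=(R-i\Omega)\p_\psi+N\p_1$. This field is smooth, and its squared length for $e^\psi g_+$ is $N$. We proceed likewise for $X_2$. Thus $T_1\oplus T_2$ extends to a smooth Hermitian bundle over $\cN^*$, with a smooth map to $\mathrm T\cN^*$ and a nowhere zero section $Z$ in its kernel.

This map is onto. Over $\mathcal D$, the real parts of the two new fields project to $N\p_1$ and $N'\p_2$, and the imaginary part of the first moves $(\psi,\Omega)$ with velocity $-(\Omega,\frac12\p_\psi\cP)\ne0$. Over $\{N=0\}$, we have $X_1\psi=1$ and $2X_1\Omega=i\p_1N\ne0$, while $T_2$ moves $(x,y)$.

The quotient metric of $g_+$ and $|Z|$ are therefore smooth on $\cN^*$. For a Kähler surface, the curvature of the connection $Z^\perp$ is determined by the $1$-jets of these data and of $\di x$ \cite[\S2]{leb}. So it extends to a smooth closed $2$-form $F$ on $\cN^*$. By density, every circle bundle over an open subset of $\cN^*$ with a connection of curvature $F$ carries the required ambikähler structure.

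{\em Step 4: the nodes.} On the bundle of frames $(X,Y)$ consider the coframe $(\f_j,\rho_j)$ and the functions $\mathbf v=(x,y,\psi,B,C,G,H,Z_1,Z_2)$. By \eqref{at}, $k=\p_\psi\ell-m+2U$. So $B_1,C_2,K_1,K_2$ are polynomials in $x,y,e^{\pm\psi}$. Consequently \eqref{str}--\eqref{H} and \eqref{DZ} express $\di\f_j,\di\rho_j,\di\mathbf v$ in the coframe, with coefficients which are entire functions of $\mathbf v$. The coefficients of $\di\mathbf v$ define six analytic vector fields on $\R^3\times\mathbb C^6$. The image of $\mathbf v$ is open in an orbit $\mathcal O$ of these fields, and by analyticity the hypotheses of Cartan's theorem hold on all of $\mathcal O$.

An arc of $\p\mathcal D$ ending at a node lifts to a horizontal path of finite length, because the other polynomial has a simple zero at the corner. Along this path $G,H$ satisfy a linear differential system with bounded coefficients. So $\mathbf v$ converges to a point of $\mathcal O$. Cartan's theorem at that point gives an analytic ambikähler germ satisfying all the preceding identities, in which $Z$ vanishes at the base point.

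By \eqref{DZ} and \eqref{wt}, $Z$ rotates $T_1$ and $T_2$ there with speeds $\pm w$. So it generates a circle action of period $2\pi/w$, which is free on the punctured germ. The quotient of the punctured germ maps to a punctured neighbourhood of the node by a proper local diffeomorphism. This map is a diffeomorphism, since the link is a $2$-sphere. In particular the integral of $F$ over the link is $\pm2\pi/w$.

The four links generate $H_2(\cN^*,\mathbb Z)$. Hence $F$ is the curvature of a circle bundle of period $2\pi/w$ over $\cN^*$. Near each node this bundle is isomorphic, with its connection, to the punctured germ. Adding four points gives a compact manifold. It is simply connected because $x$ is a Morse function with even indices.
\end{proof}

\section{Ambikähler structures with proportional anticanonical sections}

We can now state the classification. The families in it are not disjoint.

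\begin{thm}\label{main}
Every compact ambikähler manifold with non-constant conformal factor is equivalent to one of the following:
\begin{enumerate}
\item[(i)] a structure of Calabi type;
\item[(ii)] an ambitoric structure on a Hirzebruch surface;
\item[(iii)] a quotient $\Gamma\backslash P(\tau,\varkappa)$ from Example \ref{coh};
\item[(iv)] the Grassmannian of Example \ref{gr}, for two scalar products on $\R^4$;
\item[(v)] a manifold $M(\mu,\nu,p)$ with $(\mu,\nu,p)$ admissible.
\end{enumerate}
\end{thm}

The proof occupies this section and the next. From now on $M$ is compact, and $\widetilde M$ is its universal cover.

\begin{prop}\label{p1}
If $BC\equiv0$, the structure is of Calabi type. Otherwise $(M,J)$ and $(M,I)$ are geometrically ruled surfaces.
\end{prop}
\begin{proof}
Suppose that $BC\equiv0$, so that $H=0$, and let $z:=e^{-\psi}$. By \eqref{str} and \eqref{B},
$$\bar\p\big(z(BX+CY)\big)=zH(\bar\f_1\otimes Y+\bar\f_2\otimes X)=0.$$
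Hence $K:=J\,\mathrm{grad}\,z$ is a holomorphic Killing field. The connected set $\{K\ne0\}$ is the disjoint union of the open sets $\{B\ne0\}$ and $\{C\ne0\}$. After changing the sign of $I$ we may assume that $C\equiv0$, and then $G=0$.

Now $K,JK$ span $T_1$. By \eqref{str}, $z^{-1}g_+|_{T_2}$ is invariant along $T_1$, and by \eqref{B}, $|K|$ is locally a function of $z$. At a zero of $K$, the derivative of $K$ is non-zero with values in $T_1$. So the critical set of $z$ consists of curves tangent to $T_2$, each a non-degenerate local extremum. There are therefore exactly two such curves, and $K$ generates a circle action. The gradient flow identifies the complement of one curve with the normal bundle of the other. This gives the form in Example \ref{cal}.

Suppose next that $BC\not\equiv0$. If the canonical bundle of $J$ were trivial, $\sigma_1,\sigma_2$ would be constant multiples of a nowhere zero section. Evaluating \eqref{BC} at the maximum and the minimum of $\psi$ would give $\sigma_1=\sigma_2=0$. So there is a non-zero effective anticanonical divisor. The Kodaira dimension is thus $-\infty$, and $b^+=1$. The same argument for $I$ gives $b^-=1$. A Kähler surface of Kodaira dimension $-\infty$ with $b_2=2$ is geometrically ruled.
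\end{proof}

\begin{prop}\label{p2}
If $BC\not\equiv0$ and $u,v$ are constant, then {\rm(ii)} or {\rm(iii)} holds.
\end{prop}
\begin{proof}
Here $a,b$ are functions of $\psi$. We have $a=\dot s_u/s_u$, where $s_u:=e^\psi-ue^{-\psi}$ and $s_\infty:=e^{-\psi}$, and similarly for $b$. By \eqref{jac} and its primed version,
$$(a-b)\big(\ell-(a+b)m\big)=0,\qquad(a-\bar b)\big(\ell'-(a+\bar b)m'\big)=0.$$

1) Suppose that $u\ne v$; the case $u\ne\bar v$ is symmetric. With $s:=s_us_v$ we get $s\,\di m=m\,\di s$ on $M^\circ$, hence on $M$. So $m/s$ is locally constant and non-zero where $s\ne0$. As $m$ vanishes at the extrema of $\psi$, the numbers $u,v$ are the two extreme values of $\la$. In particular $u\neq\bar v$, and $m'/s$ is locally constant too.

Thus $M^\circ$ is the complement of the extremal sets of $\psi$. It has finitely many components, because $\psi$ fibres it properly over an interval. On the extremal sets $B=0$, and $B_1=e^\psi\dot s\,m/s$ has a non-zero limit. So these sets lie in surfaces, and $M^\circ$ is connected. After passing to an equivalent structure, $a,b,m,m',\ell,\ell'$ are given by \eqref{mc}.

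By Cartan's theorem $M^\circ$ is locally isomorphic to $P(\tau,\varkappa)$. A local isomorphism continues along all paths in $M^\circ$, since it preserves $\psi$ and the canonical frame. By Lemma \ref{ext}, $\widetilde M$ is isomorphic to $P(\tau,\varkappa)$. The deck transformations preserve the canonical frame, so they belong to $\mathrm G$. They act freely on $S$, because a rotation of $S$ has fixed points in $P$. This is (iii).

2) Otherwise $u=v$ is real or infinite, and $a=b$ is real. Let $\beta:=\al_1+\al_3$ and $\gamma:=\al_2+\al_4$. The fields $W_1:=imV_1$, $W_2:=im'V_2$ and the forms $\beta,\gamma$ are smooth on $M$. By \eqref{br}, $fW_1+f'W_2$ commutes with the $X_j$ if and only if
\begin{equation}\label{tor}
\di f=-(af+f')\gamma,\qquad\di f'=-(f+af')\beta.
\end{equation}
This system is integrable, since $\di\gamma=-\di\beta=a\beta\w\gamma$. Its solutions annihilate $\psi,m,m'$ and commute. We obtain near each point of $M^\circ$ a two-dimensional abelian algebra $\mathfrak t$ of infinitesimal automorphisms.

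We must extend $\mathfrak t$ across $\{\la=u\}$. By \eqref{BC}, $BC\,X\w Y=s_u\sigma$ and $B\bar C\,X\w\bar Y=s_u\sigma'$, where $\sigma,\sigma'$ vanish only on a negligible set $S$. Outside $S$, choose $X,Y$ so that $\sigma,\sigma'$ are positive multiples of $X\w Y$ and $X\w\bar Y$. Then $B,C$ are real on $M^\circ$. So the smooth plane field spanned by $\mathrm{Im}\,X$ and $\mathrm{Im}\,Y$ is spanned there by $W_1,W_2$.

By density, the brackets with the real and imaginary parts of $X,Y$ preserve this plane field and define a flat connection on it. Its parallel sections are infinitesimal automorphisms which continue $\mathfrak t$. By Lemma \ref{ext}, $\mathfrak t$ extends to $\widetilde M$.

Choose an extremum $o$ of $\psi$ with $\la(o)\ne u$. The system \eqref{tor} is regular near $o$, and $W_1,W_2$ vanish at $o$. Hence $\mathfrak t$ vanishes at every lift of $o$. If the base of the ruling had positive genus, some element of $\mathfrak t$ would project to a non-zero complete holomorphic vector field with infinitely many zeros on the disc or the plane. This is impossible. So $M$ is a Hirzebruch surface and $\mathfrak t$ generates a $2$-torus fixing $o$. This is (ii).
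\end{proof}

\section{Ambikähler structures with an anticanonical pencil}

Exchanging the two Kähler structures if necessary, we assume from now on that $u$ is non-constant. Let $M^*\subset M^\circ$ be the open set where $a\ne b$ and $a\ne\bar b$. By \eqref{br}, both $T_1$ and $T_2$ are bracket generating on $M^*$.

\subsection{Analyticity}

\begin{lemma}\label{neg}
The complement of $M^*$ is negligible.
\end{lemma}
\begin{proof}
We discard the complex analytic set where $\sigma_1=0$ or $\di u=0$. ``Almost everywhere'' refers to the three-dimensional measure. By Lebesgue's density theorem, if a smooth function vanishes on a subset of a hypersurface, then so do its tangential derivatives at almost every point of this subset.

By \eqref{BC}, the set $\{B=0\}$ lies in the Levi-flat hypersurface $\{\mathrm{Im}\,u=0\}$. On this set $B_{\bar1}=0$ and $B_{\bar2}=H\ne0$. So almost everywhere on it, $T_1$ coincides with the integrable complex tangent distribution of the hypersurface. It follows that $C=0$ almost everywhere on it, and then $H=C_{\bar1}=0$ almost everywhere. Hence $\{B=0\}$ is negligible, and so is $\{C=0\}$.

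Next we claim: if $f$ and $X_2f$ vanish on a set $S\subset M^\circ$, then $X_4f=V_1f=0$ almost everywhere on $S$. Indeed, near a point with $\di f\ne0$, $S$ lies in a hypersurface $\{n=0\}$ with $n$ real. Almost everywhere on $S$, $\di f$ is a non-zero multiple of $\di n$, so $X_2n=X_4n=0$. Then $[X_2,X_4]n=0$ almost everywhere, which gives $V_1n=0$.

Now let $S:=\{u=v\}\cap M^\circ$. By \eqref{ab} and \eqref{jac},
\begin{equation}\label{uv}
\frac{2\la X_3u}{(\la-u)^2}-\frac{2\la X_1v}{(\la-v)^2}=(b-a)\Big(\frac\ell m-a-b\Big).
\end{equation}
The claim for $f=u-v$, together with \eqref{uv}, gives $X_3u=X_1v=0$ and $X_4u=X_4v$ almost everywhere on $S$. As $X_2X_1v=-aX_1v$, the claim for $f=X_1v$ gives $X_1X_1v=X_3X_1v$ almost everywhere. Applying $X_1$ to \eqref{uv} at these points gives $X_1X_3u=X_1X_1v$.

On the other hand, at the same points \eqref{br} gives $mX_1X_3u=m'X_4u$ and $mX_3X_1v=-m'X_4v$. Hence $X_4u=0$, and $\di u=0$. So $S$ is negligible. The set $\{u=\bar v\}$ is treated symmetrically.
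\end{proof}

\begin{lemma}\label{an}
The structure is real analytic on the connected set $M^*$. Every germ of infinitesimal automorphism at a point of $M^*$ extends to $\widetilde M$. If a germ of $M^*$ is isomorphic to a germ of another compact ambikähler manifold, then the universal covers are isomorphic.
\end{lemma}
\begin{proof}
Consider the functions $\psi,m,m',a,b,\ell,\ell',k,k',\ell_2,\ell_1',\chi_1,\chi'_2$ and their conjugates. We claim that their derivatives along the frame are universal rational functions of them, regular on $M^*$.

By the symmetries and \eqref{br}--\eqref{chi}, only $X_4\ell_2$, $X_1\chi_1$ and $X_3\chi_1$ remain to be considered. The first is obtained by applying $X_4$ to $\chi_1-\chi_3=q(\ell_2-\ell_4)$. Applying $[X_2,X_4]$ to $\chi_1$ determines $V_1\chi_1$, by an expression not involving $\chi'$. Then applying
$$[X_2,V_1]=-aX_1+bX_3+(a-b)X_2$$
to $\chi_1$ determines $aX_1\chi_1-bX_3\chi_1$. Since $a\ne b$, the claim follows.

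By Cartan's theorem the structure is analytic on $M^*$. Killing fields therefore continue along paths in $M^*$ \cite{nom}. A local isomorphism into a complete manifold also continues along such paths, since it preserves the above functions and the frame. We conclude by Lemmas \ref{ext} and \ref{neg}.
\end{proof}

In particular, an analytic identity which holds on an open subset of $M^*$ holds on all of it.

\begin{lemma}\label{gen}
None of $\Sigma,\Sigma',\Delta$ vanishes identically.
\end{lemma}
\begin{proof}
If $\Sigma\equiv0$, then $V_1m=V_2m=0$ and $\Delta=2(a-\bar b)\ne0$. So $m$ is locally a function of $\psi$. Then $\ell=(a+b)m$ and $\ell_2=2(1+ab)m$, and \eqref{jac} gives $X_3a=1-a^2$. Thus $X_3u=0$, and applying $[X_1,X_3]$ to $u$ gives $X_4u=0$. This contradicts our assumption. The case of $\Sigma'$ is symmetric. If $\Delta\equiv0$, then \eqref{ab} and \eqref{jac} give $0=(X_1+X_3)\Delta=-\frac12\Sigma\Sigma'$.
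\end{proof}

\subsection{A dichotomy}
Call a function $f$ {\em basic} if $\di f\w\di\psi\w\di m\w\di m'=0$. For a constant $\kappa$ we write
$$E:=\ell+\kappa\ell',\qquad\mathfrak s:=k+\kappa k'+3m+3\kappa m'.$$

\begin{prop}\label{dich}
Either $\ell$ and $\ell'$ are basic, or $E=\mathfrak s=0$ for $\kappa=1$ or $\kappa=-1$.
\end{prop}
\begin{proof}
We work on a small open set where $\Sigma\Sigma'\Delta\ne0$ and $a\ne\bar a$. Since $\eta(V_1)=-m'\Sigma'$, the forms $\di\psi,\eta,\eta'$ are independent. By Lemma \ref{par}, $\chi=\kappa\eta$ and $\chi'=\kappa'\eta'$ for some real functions $\kappa,\kappa'$. Differentiating gives $\di\kappa\w\eta=\di\psi\w(\di\ell+\kappa\,\di\ell')$. Hence
$$\di\ell+\kappa\,\di\ell'\in\mathrm{span}(\di\psi,\eta),\qquad\di\ell'+\kappa'\di\ell\in\mathrm{span}(\di\psi,\eta').$$
If $\kappa\kappa'\not\equiv1$, then $\ell,\ell'$ are basic. If $\kappa\kappa'\equiv1$, then $\di\ell+\kappa\,\di\ell'$ is a multiple of $\di\psi$. So $\di\kappa$ is a multiple of both $\eta$ and $\eta'$, and $\kappa$ is constant. Then $E$ is a function of $\psi$.

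In this case we apply $X_1-X_2$ to the identity $\ell_2+\kappa\big(k'+m'-(a-b)m\big)=\dot E$. We use \eqref{jac}, \eqref{pro} and $\chi'=\eta'/\kappa$, and we eliminate $\ell_2,\ell_1'$ by means of $\ell_j+\kappa\ell_j'=\dot E$. With $n:=\kappa-\kappa^{-1}$ and $\Theta:=\kappa\ell+\ell'$, the result is
\begin{equation}\label{T}
\begin{split}
a(\mathfrak s-\dot E-\Theta)&+n\big(\kappa(a-b)m-(a-\bar b)m'\big)\\
&=E-(\kappa+\kappa^{-1})\dot E+\kappa^{-1}k+\kappa^2k'+(2\kappa+\kappa^{-1})m+(2+\kappa^2)m'.
\end{split}
\end{equation}
The right-hand side is real. We distinguish two cases.

1) If $\kappa=\pm1$, then \eqref{T} reads $a(\mathfrak s-\dot E-\kappa E)=E-2\kappa\dot E+\kappa\mathfrak s$. Both sides vanish, as $a$ is not real. Hence $\mathfrak s=3\kappa E$, and $E$ is a constant multiple of $e^{2\kappa\psi}$, on the whole of $M^*$. By \eqref{br}, $\ell$ and $\ell'$ are the divergences, for the metric $e^\psi g_+$, of the fields $mX_1$ and $m'X_2$, which are smooth on $M$. So $E$ has zero integral, and $E=\mathfrak s=0$.

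2) If $\kappa^2\ne1$, we take the imaginary parts of \eqref{T} and of its image under the formal symmetry, which changes the sign of $\kappa$. Eliminating $\mathfrak s-\dot E$ gives
$$\Theta(\varrho^2-1)=2n\varrho\,\Phi,\qquad\text{where }\Phi:=\kappa m+m',\quad\varrho:=\Sigma/\Sigma'.$$
So $\Phi=r(\varrho^2-1)$ and $\Theta=2nr\varrho$ for some function $r$. By \eqref{chi} we have $V_2\ell=\kappa m\Sigma'$ and $V_1\ell'=\kappa^{-1}m'\Sigma$. Together with \eqref{jac} this gives
$$V_1\Phi=m'\Sigma',\quad V_1\Theta=-nm'\Sigma,\quad V_2\Phi=\kappa m\Sigma,\quad V_2\Theta=n\kappa m\Sigma'.$$
In particular $r\not\equiv0$. The function $F:=r(\varrho^2+1)$ satisfies $F^2=\Phi^2+\Theta^2/n^2$. Differentiating, we get $V_1F=-m'\Sigma'$ and $V_2F=\kappa m\Sigma$. So $V_1$ and $V_2$ annihilate $F+m'-\kappa m$, which is a function of $\psi$ because $\Delta\ne0$. Hence $F$ and $\Theta$ are basic. As $E$ is basic too, so are $\ell$ and $\ell'$.
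\end{proof}

\subsection{The conformally flat case}

\begin{prop}\label{p3}
If $\ell,\ell'$ are not both basic, then {\rm(iv)} holds.
\end{prop}
\begin{proof}
The structure has four independent scalar invariants, so it has no local infinitesimal automorphism. Let $\kappa=\pm1$ be given by Proposition \ref{dich}. Let $g^\kappa$ be equal to $e^\psi g_+$ on $T_1$ and to $\kappa e^\psi g_+$ on $T_2$. The possibly indefinite metrics $e^{\mp\psi}g^\kappa$ are Kähler, with Kähler forms $\omega_\pm$.

By \eqref{curv}, the scalar curvature of $g_+$ is a constant multiple of
$$K_1+K_2+2B_1+2C_2-|B|^2-|C|^2=e^\psi\big(3(\ell+\ell')-k-k'-3m-3m'\big).$$
This is a consequence of \eqref{br} and \eqref{om} alone, so the formal symmetry applies to it. Exchanging $g_+$ and $g_-$ changes the signs of $\ell,\ell'$ and preserves $m,m',k,k'$. Hence the scalar curvatures of $e^{\mp\psi}g^\kappa$ are multiples of $\mathfrak s\mp3E=0$. The self-dual Weyl tensor of a Kähler surface is a multiple of its scalar curvature, and our two Kähler structures have opposite orientations. So $g^\kappa$ is conformally flat.

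We obtain a developing map from $\widetilde M$ to $S^4$ if $\kappa=1$, and to $\mathrm{Gr}$ if $\kappa=-1$. As in \cite{pon}, we view the parallel forms $\omega_\pm$ as conformal Killing forms. Local conformal Killing $2$-forms on the flat model extend globally. They form the representation $\Lambda^3\R^{5,1}$, respectively $\Lambda^3\R^{3,3}$, of the conformal group \cite{gs}.

The holonomy of the developing map lies in the stabilizer of our two forms. This is an algebraic group whose Lie algebra consists of infinitesimal automorphisms, so it is finite. The developing map thus descends to a finite cover of $M$, which it identifies with the model. Since $S^4$ is not Kähler, $\kappa=-1$.

Under $\mathfrak{sl}(4,\R)$ we have $\Lambda^3\R^{3,3}=S^2\R^{4*}\oplus S^2\R^4$. The two summands give the forms of the two duality types, by restricting a quadratic form to $\Pi$ or to the annihilator of $\Pi$. Our forms define complex structures at every point, so both quadratic forms are definite. Up to equivalence, $\omega_\pm$ are then the forms of Example \ref{gr}. Together with the conformal class of $g^{-1}$ they determine the structure. Finally, the cover is trivial, since no non-trivial finite group acts freely and holomorphically on $\CP^1\times\CP^1$.
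\end{proof}

\subsection{The case of a circle action}

\begin{lemma}\label{circ}
If $\ell,\ell'$ are basic, then $M$ or a double cover of $M$ has an infinitesimal automorphism $Z$ such that $Z\lrcorner\omega_+$, $Z\lrcorner\omega_-$ and $\di\psi$ are generically independent.
\end{lemma}
\begin{proof}
The map $(\psi,m,m'):M\to\R^3$ has rank three where $\Sigma\Sigma'\ne0$. By Sard's theorem some such point lies on a regular fibre. The component of this fibre is a circle, with a neighbourhood fibred by circles over a ball. The functions $\ell,\ell'$ and the forms $\eta,\eta'$ are pulled back from the ball. So is the coefficient $\varrho$ of $\eta$ in $\di\ell$, in the basis $\di\psi,\eta,\eta'$. Evaluating on $V_1$ gives $\varrho=\Sigma/\Sigma'$, and we may assume that $\varrho\ne0$.

The field $Z_0$ defined by $Z_0\lrcorner\omega_\pm=e^{\mp\psi}(\eta\mp\varrho^{-1}\eta')$ is nowhere zero and annihilates $\eta,\eta',\di\psi$. Multiplying it by its period function, we get a field $Z$ generating a circle action along the fibres. The forms $\mathcal L_Z\omega_\pm=\di(Z\lrcorner\omega_\pm)$ are pulled back from the ball, so they are invariant. Their averages over the action are zero, so they vanish.

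Thus $Z$ preserves $\omega_\pm$ and $\psi,m,m'$, hence also $T_1,T_2,V_1,V_2$. It follows that $[Z,X_1]=[Z,X_3]=fV_1$ and $[Z,X_2]=[Z,X_4]=f'V_2$ for some functions $f,f'$. Apply $\mathcal L_Z$ to the first line of \eqref{br}. The $X_3$-component of the first equation gives $X_2f=(b-a)f$, and the $X_1$-component of the second gives $X_2f=(a-b)f$. So $f=0$ on $M^*$, and symmetrically $f'=0$. Hence $Z$ is an infinitesimal automorphism. By Lemma \ref{an} it extends to $\widetilde M$.

An infinitesimal automorphism preserves $\psi,m,m'$ and the canonical frame, so it is a constant multiple of $Z$. The deck group thus preserves the line $\R Z$. It also preserves the non-zero discrete group of those $t$ for which $\exp(tZ)$ is a deck transformation. So it acts on $Z$ by $\pm1$.
\end{proof}

\begin{prop}\label{p4}
If $\ell,\ell'$ are basic, then {\rm(v)} holds.
\end{prop}
\begin{proof}
We replace $M$ by the cover given by Lemma \ref{circ}. Let $x,y$ be the moment maps of $Z$ on $\widetilde M$. By analyticity, the identities of Lemma \ref{biq} hold everywhere. A deck transformation translates $(x,y)$ and preserves $N$. If the translation were non-zero, $N$ would be a polynomial of degree at most two in one linear form. By \eqref{mN}, $m$ would then depend on $\psi$ only, contrary to Lemma \ref{gen}. So $x,y$ are defined on $M$. We write
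$$\cP:=mN-R^2=m'N'-R'^2=A_0(x,y)-\la A_+(x)-\la^{-1}A_-(y).$$

{\em Step 1: the zeros of $Z$.} At a zero we have $N=N'=R=R'=0$. By \eqref{DZ}, the rotation speeds of $Z$ on $T_1,T_2$ are $-w_1,-w_2$, where $w_1:=\p_1N$ and $w_2:=\p_2N'$. Since $R=R'=0$, the differentials of the polynomials at this point are
\begin{equation}\label{dN}
2\di N=w_1(e^\psi\di x+e^{-\psi}\di y),\qquad2\di N'=w_2(e^\psi\di x-e^{-\psi}\di y).
\end{equation}
There $4A_+=N_y^2=N_y'^2$, so $|w_1|=|w_2|\ne0$. The zeros are thus isolated. The isometry $\exp(2\pi Z/w_1)$ is the identity near the zero, hence on $M$. So $|w_1|$ is the same at all zeros.

Now $x$ and $y$ are Morse functions with even indices. So $M$ is simply connected. By Proposition \ref{p1} it is a Hirzebruch surface, and $Z$ has four zeros. As a Hirzebruch surface has no free holomorphic involution, no cover was needed.

The zeros with $w_1w_2>0$ are the two extrema of $x$, and the other two are the extrema of $y$. Within each pair, $w_1$ and $w_2$ change sign. Let $\epsilon$ be the sign of $w_1w_2$. Since $\omega_+\w\omega_-=0$, the localization formula \cite{ab} gives
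$$\textstyle\sum\epsilon x=\sum\epsilon y=\sum\epsilon xy=0.$$
After adding constants to $x,y$, the zeros are therefore mapped to $\pm(x_1,y_1)$ and $\pm(x_2,y_2)$, where
$$x_1y_1=x_2y_2=:s_0,\qquad|x_2|<|x_1|,\qquad|y_1|<|y_2|.$$

{\em Step 2: $N$ and $N'$ are even.} The odd part $O$ of $N$ is a combination of $x,y,x^2y,xy^2$. It vanishes at the linearly independent points $(x_j,y_j)$. Hence $O=(xy-s_0)L$ with $L$ linear. Likewise the odd part of $N'$ is $O'=(xy-s_0)L'$. At $(x_j,y_j)$, both $\di O$ and $\di O'$ are thus multiples of $\di(xy)$.

Let $\psi_\pm$ be the values of $\psi$ at the zeros over $\pm(x_j,y_j)$. If $\psi_+\ne\psi_-$, then \eqref{dN} shows that $\di O$ and $\di O'$ are non-zero multiples of $\di x-e^{-\psi_+-\psi_-}\di y$ and $\di x+e^{-\psi_+-\psi_-}\di y$ respectively. These two forms are independent, a contradiction. So $\psi_+=\psi_-$ and $\di O=\di O'=0$ at both points. Hence $L=L'=0$.

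{\em Step 3: the image of $(x,y)$.} The $T_1$-component of $Z$ is a complete vector field. It fixes $x,y$ and moves $\psi$ with velocity $-2\Omega=\mp2\sqrt{\cP}$. Since $\psi$ is bounded, at each point with $\Omega\ne0$ the quadratic polynomial $\la\cP$ has two positive roots, which lie in the range of $\la$. At such points $A_0,A_+,A_-$ are positive, and $A_-/A_+$ is bounded above and below by positive constants.

Suppose that $A_+(x_0)=0$ for a value $x_0$ of $x$. By Step 1 it is not an extreme value. By density, $A_-(y)=0$ on the level set $\{x=x_0\}$, so $y$ is locally constant there. Then $Z$ is tangent to $T_1$ or to $T_2$ at each point of this set. So $T_2$ or $T_1$ is tangent to an open piece of it. This is impossible, as that piece meets $M^*$. Thus $A_+$, and similarly $A_-$, is positive on $M$. So is $A_0$, because $\cP\ge0$.

The map $(x,y)$ is a submersion where $NN'>0$. Its image is therefore the closure of a union of components of $\{N>0,\,N'>0\}$. As in Step 1 of Proposition \ref{exist}, these components are quadrilaterals with monotone sides and disjoint closures. By connectedness there is only one, say $\mathcal D$. The component $-\mathcal D$ shares a corner with it, so $\mathcal D=-\mathcal D$. The interval $\mathcal D\cap\{x=0\}$ is symmetric, so $\mathcal D$ contains the origin.

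{\em Step 4: the coefficients.} Write $N=n_0+n_1x^2+n_2y^2+n_3xy+n_4x^2y^2$, and similarly for $N'$. Then $n_0,n_0'>0$. Moreover $A_+(0)=-n_0n_2$ and $A_-(0)=-n_0n_1$ are positive. Rescaling $Z,g_+,g_-$, we may assume that $n_0=1$ and $n_1=n_2=-1$. Define $\mu,\nu,\delta,p$ by
$$m(0,0,\psi)=\mu-\la-\la^{-1},\qquad\nu:=n_3+\mu,\qquad\delta:=n_4,\qquad p:=n_0'.$$
Then $\mu>2$, since $\cP(0,0,\cdot)$ takes positive values along a non-constant motion or has a double root, and the latter is excluded by the identity obtained below. To see this, we compare coefficients in $mN-R^2=m'N'-R'^2$. Those of $\la^{\pm1}$ give $n_1'=n_2'=-1/p$ and $n_4'=p\delta$. The constant term and the coefficient of $x^2$ in $A_0$ give $m'(0,0,\psi)=m(0,0,\psi)/p$ and $n_3'=\mu/p-p\nu$. The coefficient of $xy$ in $A_0$ gives $p^2(\nu^2-4\delta)=\mu^2-4$. So \eqref{NN}, \eqref{mm} and \eqref{disc} hold. At a point with $\Omega\neq0$ the left-hand side of \eqref{disc} is positive, whence $\mu^2>4$; and $\mu=A_0(0,0)>0$.

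By Step 3, $(\mu,\nu,p)$ is admissible. The functions in \eqref{br} and the action \eqref{th} of the frame are the same on $M$ and on $M(\mu,\nu,p)$. By Cartan's theorem the two manifolds are locally isomorphic, and by Lemma \ref{an} they are isomorphic.
\end{proof}

Propositions \ref{p1}, \ref{p2}, \ref{p3} and \ref{p4} prove Theorem \ref{main}. By \cite[Theorem 1.2]{mmp}, two non-homothetic conformal Kähler metrics on a compact four-manifold form an ambikähler structure. Combining the theorem with the constructions of Section \ref{sex}, we obtain:

\begin{cor}\label{cor}
A compact complex surface has a Kähler metric which is conformal, but not homothetic, to another Kähler metric if and only if it is one of the following:
\begin{itemize}
\item $\mathbb P(\mathcal O\oplus L)$ over a curve, with $\deg L\ne0$;
\item $\CP^1\times\CP^1$;
\item a ruled surface $\Gamma\backslash(S\times\CP^1)$ from Example \ref{coh}, where $S$ is the Euclidean or the hyperbolic plane.
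\end{itemize}
If the resulting ambikähler structure has no local infinitesimal automorphism, it is equivalent to the Grassmannian of Example \ref{gr} for a pair of scalar products with four distinct relative eigenvalues.
\end{cor}

\begin{thebibliography}{99}
\bibitem{acg1} V.~Apostolov, D.~Calderbank, P.~Gauduchon, {\em Ambitoric geometry I: Einstein metrics and extremal ambikähler structures}, J. Reine Angew. Math. 721 (2016), 109--147.
\bibitem{acg2} V.~Apostolov, D.~Calderbank, P.~Gauduchon, {\em Ambitoric geometry II: Extremal toric surfaces and Einstein 4-orbifolds}, Ann. Sci. Éc. Norm. Supér. 48 (2015), 1075--1112.
\bibitem{ab} M.~Atiyah, R.~Bott, {\em The moment map and equivariant cohomology}, Topology 23 (1984), 1--28.
\bibitem{bfm} F.~Belgun, B.~Flamencourt, A.~Moroianu, {\em Weyl connections with special holonomy on compact conformal manifolds}, Doc. Math. (2025), arXiv:2305.06637.
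\bibitem{bry} R.~Bryant, {\em Bochner--Kähler metrics}, J. Amer. Math. Soc. 14 (2001), 623--715.
\bibitem{gm} P.~Gauduchon, A.~Moroianu, {\em Killing 2-forms in dimension 4}, arXiv:1506.04292.
\bibitem{gs} A.~R.~Gover, J.~Šilhan, {\em The conformal Killing equation on forms: prolongations and applications}, Differential Geom. Appl. 26 (2008), 244--266.
\bibitem{jel} W.~Jelonek, {\em Kähler surfaces with quasi-constant holomorphic curvature}, arXiv:1403.1977.
\bibitem{jel2} W.~Jelonek, {\em Calabi type Kähler surfaces}, arXiv:2608.25949.
\bibitem{kos} B.~Kostant, {\em Holonomy and the Lie algebra of infinitesimal motions of a Riemannian manifold}, Trans. Amer. Math. Soc. 80 (1955), 528--542.
\bibitem{leb} C.~LeBrun, {\em Explicit self-dual metrics on $\CP_2\#\cdots\#\CP_2$}, J. Differential Geom. 34 (1991), 223--253.
\bibitem{mmp} F.~Madani, A.~Moroianu, M.~Pilca, {\em Conformally related Kähler metrics and the holonomy of lcK manifolds}, J. Eur. Math. Soc. 22 (2020), 119--149.
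\bibitem{mor} A.~Moroianu, {\em Conformally related Riemannian metrics with non-generic holonomy}, J. Reine Angew. Math. 755 (2019), 279--292.
\bibitem{mp} A.~Moroianu, M.~Pilca, {\em Conformal product structures on compact Kähler manifolds}, arXiv:2405.08430.
\bibitem{nag} T.~Nagano, {\em Linear differential systems with singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan 18 (1966), 398--404.
\bibitem{nom} K.~Nomizu, {\em On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960), 105--120.
\bibitem{pon} M.~Pontecorvo, {\em On twistor spaces of anti-self-dual Hermitian surfaces}, Trans. Amer. Math. Soc. 331 (1992), 653--661.
\end{thebibliography}

\end{document}
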